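\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\supp}{supp}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Regularity Under Scalar Curvature Lower Bounds]{Regularity and Compactness Under Scalar Curvature Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an a priori Sobolev estimate for Riemannian metrics with scalar curvature bounded below, in every dimension. Given a Lipschitz map from a closed oriented $n$-manifold to $\rr^n$, we divide the manifold into two parts along a hypersurface of controlled area. One part makes almost no contribution to the Jacobian of the map. The other carries coordinates in which the metric is uniformly elliptic and bounded in $W^{1,2}$. There is no hypothesis on Ricci curvature, entropy or topology, and no closeness to a model space is assumed. It follows that the mass of any intrinsic flat limit of such manifolds, with bounded volume, is accounted for by regions that are almost isometric coverings of Euclidean balls, up to holes of small boundary area. We also obtain a compactness theorem for metrics that dominate a fixed metric. When they are uniformly equivalent to it, a subsequence has a Riemannian limit to which the volume measures, the $p$-energies and the spectra all converge. The proof combines a degree inequality, obtained by slicing with families of $\mu$-bubbles, with a deformation that converts Hessians into scalar curvature.
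\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

A noncollapsed manifold with Ricci curvature bounded below looks Euclidean at most points, at a definite scale. This fact underlies the theory of Cheeger and Colding \cite{CC,Colding}, in which limit spaces are rectifiable and Riemannian almost everywhere, and volumes and spectra converge. A central problem in scalar curvature geometry is to determine how much of this survives when only the scalar curvature is bounded below. Gromov \cite{Gromov1} and Sormani \cite{Sormani} proposed studying the problem through the intrinsic flat convergence of Sormani and Wenger \cite{SW}. Limits then exist by Wenger's compactness theorem \cite{Wenger}, and the question is whether the curvature bound makes them infinitesimally Euclidean.

The test case has been the stability of the positive mass theorem, where the limit is known in advance. Huisken and Ilmanen \cite{HI} conjectured that a manifold of small mass is close to Euclidean space once a set of small boundary area is removed. The following is a local form of this notion of closeness. We write $|\cdot|$ for both volume and area.

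\begin{definition}\label{def:patch}
An \emph{$\eps$-Euclidean patch of radius $r$} in $(M^n,g)$ is a nonempty open set $U$, together with a smooth map $u$ from a neighborhood of $\overline U$ to $\rr^n$, such that $u(U)$ lies in a Euclidean ball $B_r$ and
\begin{equation}\label{eq:patch}
(1-\eps)g\le u^*g_{\mathbb E}\le(1+\eps)g\ \text{ on }U,\qquad\qquad |\partial U\cap u^{-1}(B_r)|\le \eps r^{-1}|U|.
\end{equation}
The \emph{regular set} $\mathcal R_{\eps,r}(M)$ is the union of all $\eps$-Euclidean patches of radius at least $r$.
\end{definition}

By the Poincar\'e inequality, the number of preimages in $U$ of a point of $B_r$ is constant up to a relative error $C(n)\eps$ in $L^1$. Thus a patch is an almost isometric covering of a ball, up to holes of small area.

Kazaras, Khuri and Lee \cite{KKL} proved positive mass stability in dimension three, for uniformly asymptotically flat manifolds with trivial second homology and a Ricci lower bound. They observed that the mass inequality of \cite{BKKS} supplies the $L^2$ Hessian estimate on which the Cheeger-Colding method depends. Dong and Song \cite{DS} proved the Huisken-Ilmanen conjecture from the same estimate, and Wang and Zhang \cite{WZ} extended their theorem to all dimensions. In all three works the Hessian is controlled by the mass, and the manifolds are close to a rigid model. Less is known away from such models. Lee, Naber and Neumayer \cite{LNN} proved regularity and compactness when Perelman's entropy is almost Euclidean. Compactness is also known for rotationally symmetric metrics and certain warped products \cite{PTW,TW}. Mazurowski and Yao \cite{MY} have studied the persistence of scalar curvature bounds under weak limits.

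Two phenomena restrict what can hold in general. The product of any closed manifold with a small round $2$-sphere has positive scalar curvature, so some regions have no regularity at all. Also, distances can be shortened along thin sets at little cost in scalar curvature \cite{BKS,KX,LNN}, so the distance function need not reflect the regularity that is present. Our main theorem says that the irregular regions contribute almost nothing to the fundamental class, as it is seen by Lipschitz maps. For $f=(f_1,\dots,f_n):M\to\rr^n$ we write $Jf=df_1\wedge\cdots\wedge df_n$.

\begin{theorem}\label{t:main}
Given $n\ge2$ and $\eps>0$, there is a constant $C=C(n,\eps)$ with the following property. Let $(M^n,g)$ be a closed oriented Riemannian manifold with $R_g\ge-1$, and let $f:M\to\rr^n$ have $1$-Lipschitz components. Then there is a smoothly bounded open set $G\subset M$, possibly empty, and an immersion $u:\overline G\to\rr^n$ with $\int_G|u-f|^2\,dV\le\eps|M|$, such that if $g=\sum g_{ij}\,du_i\,du_j$ on $G$, then
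\begin{enumerate}
\item the metric is uniformly elliptic, $C^{-1}I\le (g_{ij})\le CI$;
\item the metric, its scalar curvature and the boundary of $G$ satisfy
\[
|\partial G|+\int_G\Big(\sum_{i,j}|\nabla g_{ij}|^2+|R_g|\Big)dV\le C|M|;
\]
\item for every $1$-Lipschitz function $f_0:M\to[-1,1]$,
\[
\Big|\int_{M\setminus G}f_0\,Jf\Big|\le\eps|M|.
\]
\end{enumerate}
\end{theorem}

This is a scalar curvature counterpart of the harmonic coordinate estimates of Anderson and Cheeger \cite{AC}, which assume lower bounds on Ricci curvature and injectivity radius. An oriented uniformly asymptotically flat manifold with $R_g\ge0$ can be truncated and closed up with a flat torus while keeping $R_g\ge-1$. The theorem therefore also applies in the setting of \cite{KKL}, with no Ricci bound and no smallness of the mass. For intrinsic flat limits it has the following consequence.

\begin{theorem}\label{t:flat}
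Let $(M_l^n,g_l)$ be closed oriented manifolds with $R_{g_l}\ge-1$ and $|M_l|\le V$. Suppose that they converge in the intrinsic flat sense, so that after distance preserving embeddings into a complete metric space $Y$ they converge to an integral current $T$, with mass measure $\|T\|$. Then for every $\eps>0$ and every open set $O\subset Y$,
\begin{equation}\label{eq:flat}
\|T\|(O)\le\lim_{r\to0}\ \liminf_{l\to\infty}\big|\mathcal R_{\eps,r}(M_l)\cap O\big|.
\end{equation}
In particular, if the limit is not the zero space then for large $l$ the $M_l$ contain $\eps$-Euclidean patches of a definite size. If the volumes converge to the mass of the limit, then $\limsup_l|M_l\setminus\mathcal R_{\eps,r}(M_l)|\to0$ as $r\to0$.
\end{theorem}

This gives a form of the conjectured Euclidean structure in all dimensions, with closeness understood up to excision as in \cite{HI}. When distances are bounded from below, the coordinates can be made injective, and we obtain a compactness theorem.

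\begin{theorem}\label{t:compact}
Let $(M^n,g_0)$ be a closed oriented Riemannian manifold, and let $g_l$, $l\ge1$, be smooth metrics on $M$ with $R_{g_l}\ge-1$, $g_l\ge g_0$, and $|M|_{g_l}\le V$.
\begin{enumerate}
\item[(a)] For each $\eps>0$ there are open sets $G_l$ with $|M\setminus G_l|_{g_0}\le\eps$, and embeddings $u_l$ of $G_l$ into a fixed ball of $\rr^n$, satisfying (1) and (2) of Theorem~\ref{t:main} with $C=C(g_0,V,\eps)$. Along a subsequence, the sets $u_l(G_l)$ converge in measure to a set $\Omega$. Moreover the coefficients of $(u_l)_*g_l$, extended by zero, converge in $L^p$ for all $p<\infty$ to those of a measurable Riemannian metric on $\Omega$.
\item[(b)] Suppose also that $g_l\le\Lambda g_0$. Then there is a subsequence and a bounded, uniformly positive, measurable Riemannian metric $g_\infty$ on $M$ such that $dV_{g_l}\to dV_{g_\infty}$ weakly, and for every $1<p<\infty$ the energies $\int_M|dv|^p_{g_l}dV_{g_l}$ $\Gamma$-converge in $L^p$ to $\int_M|dv|^p_{g_\infty}dV_{g_\infty}$. In particular the eigenvalues of the Laplacian, and the $d_p$ distances of \cite{LNN} for $p>n$, converge to those of $g_\infty$.
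\end{enumerate}
\end{theorem}

Without the curvature bound, oscillating metrics homogenize to limits that are not Riemannian. For example, let $g_l=a(lx_1)^2g_{\mathbb E}$ on a unit torus, with $n\ge3$ and $a>0$ periodic and nonconstant. The coefficient matrix of the limiting Dirichlet energy has determinant at most $(\int a^{n-2})^n$. Part (b) would require the strictly larger value $(\int a^n)^{n-2}$.

These results leave some questions open. In the generality of Theorems~\ref{t:main} and \ref{t:flat}, we do not show that a patch with several sheets splits into single sheets. The boundary of $G$ is bounded, and is small only at the scale of the patches. We also make no claim about the scalar curvature of the limits.

The proof has two ingredients. The first is a version of the area formula in which weighted scalar curvature enters with a favorable sign (Theorem~\ref{t:degree}). It shows that regions of large weighted scalar curvature carry no degree. Its proof uses the dimension descent of Schoen and Yau \cite{SY1} with Gromov's $\mu$-bubbles \cite{Gromov2}, and integrates over a whole family of slices, as in Stern's method \cite{Stern} and the Alexandrov-Bakelman-Pucci estimate. Singularities are removed with superharmonic functions, an idea from Bi-Hao-He-Shi-Zhu \cite{BHHSZ} and Brendle-Wang \cite{BW}; see also \cite{BZ}. Other recent results showing that scalar curvature limits the fundamental class are the width and simplicial volume estimates of \cite{OAI}, which we do not use.

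The second ingredient is that stretching a metric along the gradient of a suitable function adds the squared Hessian of that function to the weighted scalar curvature. This is a variant of the Schoen-Yau identity for Jang graphs \cite{SY2}, which was used for Hessian estimates in \cite{WZ}. Together, the two ingredients show that a regularization $u$ of $f$ has Hessian bounded in $L^2$ on the region that carries the degree. As in \cite{DS}, we then cut along level sets of functions of the Gram matrix of $du$.

Section~\ref{sec2} collects background material. The degree inequality is proved in Section~\ref{sec3}. In Section~\ref{sec4} we describe the stretching and use it to discard regions of large scalar curvature. Theorem~\ref{t:main} is proved in Section~\ref{sec5}, and Theorems~\ref{t:flat} and \ref{t:compact} in Sections~\ref{sec6} and \ref{sec7}.

\section{Background}
\label{sec2}

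A \emph{weighted manifold} $(N,g,\mu)$ is a Riemannian manifold with a measure $\mu=\rho\,dV$, where $\rho$ is smooth and positive. We write $\Div_\mu X=\rho^{-1}\Div(\rho X)$ and $\Delta_\mu=\Div_\mu\nabla$. Perelman's weighted scalar curvature \cite{Perelman} is
\[
S(g,\mu)=R_g-2\Delta\log\rho-|\nabla\log\rho|^2 .
\]
For a smooth function $\psi>0$, direct computation gives
\begin{equation}\label{eq:weight}
S(g,\psi\mu)=S(g,\mu)-2\psi^{-1}\Delta_\mu\psi+|\nabla\log\psi|^2 .
\end{equation}
Let $\Sigma$ be a hypersurface with unit normal $\nu$ and second fundamental form $A$. It inherits a metric $g_\Sigma$ and the measure $\mu_\Sigma=\rho\,dV_\Sigma$, and its weighted mean curvature is $H=\tr A+\nu(\log\rho)$.

\begin{lemma}[Slicing identity]\label{lem:slice}
If $\dot H$ is the first variation of $H$ under a deformation with normal speed $\varphi>0$, then
\begin{equation}\label{eq:slice}
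S(g_\Sigma,\varphi\mu_\Sigma)=S(g,\mu)+|A|^2+H^2+2\varphi^{-1}\dot H+|\nabla_\Sigma\log\varphi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $q=|A|^2+\Ric(\nu,\nu)-\nabla^2\log\rho\,(\nu,\nu)$. The Gauss equation gives $S(g_\Sigma,\mu_\Sigma)=S(g,\mu)+|A|^2+H^2-2q$, while $\dot H=-\Delta_{\mu_\Sigma}\varphi-q\varphi$. Now apply \eqref{eq:weight}.
\end{proof}

Given a smooth function $h$, a \emph{$\mu$-bubble} is a set $\Omega$ of locally finite perimeter that minimizes
\[
\mathcal A_h(\Omega)=\int_{\partial^*\Omega}\rho\,d\mathcal H^{k-1}-\int_\Omega h\,d\mu,\qquad k=\dim N,
\]
under compactly supported modifications. Such sets are almost minimizers of perimeter, so the following classical facts apply; see \cite[Part III]{Maggi} and \cite{Simon}.

\begin{theorem}[Regularity and compactness of $\mu$-bubbles]\label{t:gmt}
The boundary of a $\mu$-bubble is the disjoint union of a smooth hypersurface $\Sigma$, on which $H=h$ for the outer normal, and a closed set $Z$ of Hausdorff dimension at most $k-8$, which is empty if $k\le7$. If $h_i\to h$ smoothly on compact sets, then any sequence of $\mu$-bubbles for $h_i$, possibly defined only on an exhaustion of $N$, subconverges in $L^1_{\mathrm{loc}}$ to a $\mu$-bubble for $h$. Near each point of the smooth part of the limit, the boundaries converge smoothly as graphs.
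\end{theorem}

We will regularize functions with the capillarity equation used in \cite{SY2}.

\begin{lemma}[Capillarity equation]\label{lem:pde}
Let $(N,g,\mu)$ be closed, $f\in C^\infty(N)$, and $\tau>0$. There is a smooth solution of
\begin{equation}\label{eq:pde}
\Div_\mu(W^{-1}\nabla u)=\tau(u-f),\qquad W=\sqrt{1+|\nabla u|^2}.
\end{equation}
It satisfies $\min f\le u\le\max f$, and it minimizes $\int_N\big(W+\frac\tau2(u-f)^2\big)d\mu$.
\end{lemma}

\begin{proof}
The bounds on $u$ follow from the maximum principle. Differentiate \eqref{eq:pde} in the direction $\nabla u$ and evaluate at a maximum of $w=|\nabla u|$. This gives $\tau(w^2-w|\nabla f|)\le Cw^2/W$, where $-C$ is a lower bound for $\Ric-\nabla^2\log\rho$. So $w$ is bounded, and higher estimates follow from the De Giorgi and Schauder theories. The linearized operator is invertible since $\tau>0$. Hence the continuity method applies, starting from $f=0$. The functional is convex, so its critical point is a minimizer.
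\end{proof}

\section{A Degree Inequality}
\label{sec3}

\textbf{Notation:} if $U$ is a relatively compact open subset of an oriented $k$-manifold and $F:\overline U\to\rr^k$ is continuous, then $\deg(F,U,y)$ is the Brouwer degree for $y\notin F(\partial U)$. We set it equal to zero for $y\in F(\partial U)$.

\begin{theorem}[Degree inequality]\label{t:degree}
Let $(N^k,g,\mu)$ be an oriented weighted manifold, $k\ge1$. Let $F:N\to\rr^k$ and $\xi:N\to\rr$ be smooth, suppose that $\{\xi\ge0\}$ is compact, and let $U=\{\xi>0\}$. Then
\begin{equation}\label{eq:degree}
\int_{\rr^k}|\deg(F,U,y)|\,dy\le\int_U\Big(\frac{P_+}{k}\Big)^kdV,\qquad P=\sum_{i=1}^k|\nabla F_i|+2|\nabla\xi|^2-\frac12\xi^2S(g,\mu).
\end{equation}
\end{theorem}

The proof is by induction on $k$. We replace the level sets of $F_1$ by the boundaries of $\mu$-bubbles in $U$ for the functions
\[
h_t=\xi^{-2}(t-F_1),\qquad t\in\rr .
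\]
Until the proof is complete, constants may depend on all the data in Theorem~\ref{t:degree}. The first lemma constructs the slices and shows that they approach the level sets near $\partial U$.

\begin{lemma}\label{lem:bubbles}
There are $\mu$-bubbles $\Omega_t\subset U$ for $h_t$, increasing and right continuous in $t$, with the following properties. Outside the set $E_t=\{x\in U:|F_1-t|\le C\xi\}$, where $C$ is independent of $t$, the set $\Omega_t$ agrees with $\{F_1<t\}$. For almost every $t$, the boundary of $\Omega_t$ in $U$ has finite area.
\end{lemma}

\begin{proof}
First minimize $\mathcal A_{h_t}$ among subsets of a smooth domain compactly contained in $U$. If $\Omega,\Omega'$ are minimizers for $t<t'$, then
\[
\mathcal A_{h_t}(\Omega\cap\Omega')+\mathcal A_{h_{t'}}(\Omega\cup\Omega')\le\mathcal A_{h_t}(\Omega)+\mathcal A_{h_{t'}}(\Omega')-\int_{\Omega\setminus\Omega'}(h_{t'}-h_t)\,d\mu,
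\]
so $\Omega\subset\Omega'$. Exhausting $U$, we obtain nested $\mu$-bubbles for all rational parameters. Let $\Omega_t$ be the intersection of those with parameter greater than $t$. It is a $\mu$-bubble by Theorem~\ref{t:gmt}.

For $x\in U$ put $\sigma=c\,\xi(x)$. Here $c$ is so small that $B_\sigma(x)$ is uniformly equivalent to a Euclidean ball and $\xi/\xi(x)\in[\frac12,2]$ on it. Let $a(s)=\mu(\Omega_t\cap B_s(x))$. Comparison with $\Omega_t\setminus B_s(x)$ gives, for almost every $s<\sigma$,
\begin{equation}\label{eq:compare}
\int_{\partial^*\Omega_t\cap B_s(x)}\rho\,d\mathcal H^{k-1}-\int_{\Omega_t\cap B_s(x)}h_t\,d\mu\le a'(s).
\end{equation}
Suppose that $a(s)>0$ for all $s>0$, and that $h_t\le-\lambda<0$ on $B_\sigma(x)$. Then $a'\ge\lambda a$, and the isoperimetric inequality gives $a'\ge C^{-1}a^{1-1/k}$. Hence
\[
C\sigma^k\ge a(\sigma)\ge e^{\lambda\sigma/2}a(\sigma/2)\ge C^{-1}e^{\lambda\sigma/2}\sigma^k,
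\]
and so $\lambda\le C/\xi(x)$. Since $F_1$ is Lipschitz on $\overline U$, it follows that $F_1-t\le C\xi$ on the support of $\Omega_t$. The same argument applies to the complement, which proves the first property.

If $x$ lies on the boundary of $\Omega_t$, we now know that $|F_1-t|\le C'\xi$ on $B_\sigma(x)$. By \eqref{eq:compare}, the boundary has area at most $C\sigma^{k-1}$ in $B_{\sigma/2}(x)$. The Vitali covering lemma then bounds its total area by
\[
C\int_{U\cap\{|F_1-t|\le C'\xi\}}\xi^{-1}dV.
\]
The integral of this expression over $t\in\rr$ is $2CC'|U|$, so it is finite almost everywhere.
\end{proof}

Let $\Sigma_t$ and $Z_t$ be the smooth and singular parts of the boundary of $\Omega_t$ in $U$. Next we show that almost every slice moves with a definite normal speed.

\begin{lemma}\label{lem:lapse}
For almost every $t$ there is a smooth function $\varphi>0$ on $\Sigma=\Sigma_t$ such that
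\begin{equation}\label{eq:sweep}
\int_\Sigma P_+^k\,\varphi\,dV_\Sigma\le\frac{d}{dt}\int_{\Omega_t}P_+^k\,dV
\end{equation}
and $S(g_\Sigma,\varphi\mu_\Sigma)\ge S_0+|\nabla_\Sigma\log\varphi|^2$, where
\begin{equation}\label{eq:S0}
S_0=S(g,\mu)+2\xi^{-2}\big(\varphi^{-1}-|\nabla F_1|-2\,\nu(\xi)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $t$ be a point at which the monotone functions $|\Omega_t|$ and $\int_{\Omega_t}P_+^k\,dV$ are differentiable. As $t'\downarrow t$, over each compact part of $\Sigma$ the hypersurface $\Sigma_{t'}$ is the normal graph of a function $v_{t'}\ge0$ that tends to zero smoothly. The quotients $v_{t'}/(t'-t)$ are locally bounded in $L^1$. Subtracting the equations of $\Sigma_{t'}$ and $\Sigma$ shows that they solve linear elliptic equations whose coefficients and right sides converge smoothly. By interior estimates, a subsequence converges locally smoothly to a function $\varphi\ge0$ with
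\[
\dot H=-\Delta_{\mu_\Sigma}\varphi-q\varphi=\nu(h_t)\varphi+\xi^{-2}.
\]
This equation cannot hold at a zero of $\varphi$, so $\varphi>0$. The region between the graphs lies in $\Omega_{t'}\setminus\Omega_t$, which gives \eqref{eq:sweep}. Finally we apply \eqref{eq:slice} with $H=h_t$, noting that
\[
h_t^2+2\nu(h_t)=h_t^2-4h_t\,\xi^{-1}\nu(\xi)-2\xi^{-2}\nu(F_1)\ge-\xi^{-2}\big(4\nu(\xi)^2+2|\nabla F_1|\big).\qedhere
\]
\end{proof}

The slice $\Sigma$ may be noncompact, because of $\partial U$ and because of $Z_t$. The following function will allow us to cut it off.

\begin{lemma}\label{lem:green}
There is a smooth function $\Theta\ge0$ on $\Sigma=\Sigma_t$ such that $\Delta_{\mu_\Sigma}\Theta\le1$ and the metric $\xi^{-2}(1+\Theta)^{2/3}g_\Sigma$ is complete.
\end{lemma}

\begin{proof}
Whatever the choice of $\Theta\geq0$, a divergent path of finite length in this metric must converge to a point of $Z_t$, since $\xi$ is Lipschitz and vanishes on $\partial U$. If $Z_t$ is empty we take $\Theta=0$. Otherwise $m=\dim\Sigma\ge7$ and $\mathcal H^{m-6}(Z_t)=0$.

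Exhaust $Z_t$ and $\Sigma$ by increasing compact sets $Z^l$ and $K^l$, $l\geq1$. Let $d$ be the distance in $N$ to a point $p\in Z^l$. The mean curvature of $\Sigma$ is bounded near $Z^l$, so $\Delta_{\mu_\Sigma}d^2=2m+O(d)$. Hence for small $d$,
\[
\Delta_{\mu_\Sigma}d^{3-m}\le(m-3)\,d^{1-m}\big(-1+O(d)\big)\le0 .
\]
Cutting off at a fixed radius gives functions $\Theta_p\ge0$, equal to $d^{3-m}$ for $d\le\sigma_l$, such that $\Delta_{\mu_\Sigma}\Theta_p\le C_l$ and $\|\Theta_p\|_{C^l(K^l)}\le C_l$. The constants $\sigma_l<1/l$ and $C_l$ do not depend on $p$. Cover $Z^l$ by finitely many balls $B_{r_i}(p_i)$ with $p_i\in Z^l$, $2r_i<\sigma_l$, and $C_l\sum r_i^{m-6}\le2^{-l}$. Let $\Theta$ be the sum over $l$ of the functions $\sum_ir_i^{m-6}\Theta_{p_i}$.

Then $\Theta$ is smooth, $\Delta_{\mu_\Sigma}\Theta\le1$, and $\Theta\ge2^{3-m}r_i^{-3}$ on $B_{2r_i}(p_i)$. Every tail of a path converging to a point of $Z_t$ crosses one of the annuli $B_{2r_i}(p_i)\setminus B_{r_i}(p_i)$. The length of each crossing has a fixed positive lower bound, so the path has infinite length.
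\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:degree}]
Fix a regular value $t$ of $F_1$ for which Lemma~\ref{lem:lapse} holds and $\Sigma=\Sigma_t$ has finite area. Write $F'=(F_2,\dots,F_k)$. We claim that
\begin{equation}\label{eq:claim}
\int_{\rr^{k-1}}|\deg(F,U,(t,y'))|\,dy'\le\int_\Sigma\Big(\frac{P_+}k\Big)^k\varphi\,dV_\Sigma .
\end{equation}
The theorem follows from this and \eqref{eq:sweep} by integrating in $t$. Observe that \eqref{eq:S0} gives
\begin{equation}\label{eq:P0}
P_0:=\sum_{i\ge2}|\nabla_\Sigma F_i|+2|\nabla_\Sigma\xi|^2-\frac12\xi^2S_0\le P-\varphi^{-1}.
\end{equation}

First we compare degrees. Suppose that $y=(t,y')\notin F(\partial U)$, and that $y'$ is not in the null set $F'(Z_t)$. For small $\eta$, the set $E_t\cap\{|F'-y'|\le\eta\}$ is compact in $U$ and disjoint from $Z_t$. Let $\alpha$ be a top degree form on $\rr^{k-1}$ with integral one and support in $B_\eta(y')$. By Lemma~\ref{lem:bubbles} and Stokes' theorem,
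\begin{equation}\label{eq:samedegree}
\int_\Sigma (F')^*\alpha=\int_{U\cap\{F_1=t\}}(F')^*\alpha=\deg(F,U,y).
\end{equation}

If $k=1$, this says that $\Sigma$ has at least $|\deg(F,U,t)|$ points. At each of them $S_0\le S(g_\Sigma,\varphi\mu_\Sigma)=0$, so $P\varphi\ge1$ by \eqref{eq:P0}. This proves \eqref{eq:claim}.

Now let $k\ge2$. In the rest of the proof, gradients are taken along $\Sigma$. By Lemma~\ref{lem:green}, there is a smooth proper function $\varrho\ge0$ on $\Sigma$ with $|\nabla\varrho|\le\xi^{-1}(1+\Theta)^{1/3}$. For $0<\delta<1$ set
\[
a_\delta=\log(1+\delta\Theta),\qquad\mu_\delta=e^{a_\delta/2}\varphi\mu_\Sigma,\qquad\xi_\delta=e^{-a_\delta/3}(1-\delta\varrho)\,\xi .
\]
The sets $\{\xi_\delta\ge0\}$ are compact and exhaust $\Sigma$. By \eqref{eq:weight} and Lemma~\ref{lem:lapse},
\begin{align*}
S(g_\Sigma,\mu_\delta)&\ge S_0+|\nabla\log\varphi|^2-\delta+\tfrac34|\nabla a_\delta|^2-\langle\nabla\log\varphi,\nabla a_\delta\rangle\\
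&\ge S_0-\delta+\tfrac12|\nabla a_\delta|^2 .
\end{align*}
The induction hypothesis on $U_\delta=\{\xi_\delta>0\}$ therefore yields
\begin{equation}\label{eq:induct}
\int_{\rr^{k-1}}|\deg(F',U_\delta,y')|\,dy'\le\int_{U_\delta}\Big(\frac{(P_\delta)_+}{k-1}\Big)^{k-1}dV_\Sigma,
\end{equation}
where
\[
P_\delta=\sum_{i\ge2}|\nabla F_i|+2|\nabla\xi_\delta|^2-\tfrac14\xi_\delta^2|\nabla a_\delta|^2-\tfrac12\xi_\delta^2(S_0-\delta).
\]
As $\delta\to0$ we have $P_\delta\to P_0$ pointwise. On $U_\delta$ we have $|\nabla\xi_\delta|\le\frac13\xi_\delta|\nabla a_\delta|+|\nabla\xi|+1$, and so
\[
2|\nabla\xi_\delta|^2\le\tfrac14\xi_\delta^2|\nabla a_\delta|^2+18(|\nabla\xi|+1)^2 .
\]
Also $\xi_\delta\le\xi$, and $\xi^2S_0$ is bounded below. Thus $P_\delta$ is bounded above on $U_\delta$ independently of $\delta$, and since $\Sigma$ has finite area, dominated convergence applies to the right side of \eqref{eq:induct}. On the left we use \eqref{eq:samedegree} and Fatou's lemma. It follows that the left side of \eqref{eq:claim} is at most $\int_\Sigma((P_0)_+/(k-1))^{k-1}dV_\Sigma$. By \eqref{eq:P0} and the arithmetic-geometric mean inequality,
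\[
\varphi^{-1}\Big(\frac{(P_0)_+}{k-1}\Big)^{k-1}\le\Big(\frac{P_+}k\Big)^k,
\]
and \eqref{eq:claim} follows.
\end{proof}

We will use the inequality in the following form.

\begin{corollary}\label{cor:current}
Let $(N^n,g,\mu)$ be closed and oriented with $S=S(g,\mu)\ge-5$. Let $v:N\to[0,1]$ and the components of $f:N\to\rr^n$ be smooth and $1$-Lipschitz. Then for every $\eta>0$,
\[
\Big|\int_Nv\,Jf\Big|\le e^5\Big(\eta|N|+\int_{\{S<(2n+4)\eta^{-2}\}}v\,dV\Big).
\]
\end{corollary}

\begin{proof}
Let $s\in(0,1)$ be a regular value of $v$, and apply Theorem~\ref{t:degree} with $F=f$ and $\xi=v-s$. The left side of \eqref{eq:degree} is at least $|\int_{\{v>s\}}Jf|$. We have $P\le n+5$ everywhere, and $P\le0$ wherever $v\ge s+\eta$ and $S\ge(2n+4)\eta^{-2}$. Now integrate in $s$.
\end{proof}

\section{Stretching the Metric}
\label{sec4}

In this section we lengthen the metric in the direction of a gradient while keeping the measure fixed. We use two strengths. The weaker one changes the metric by a bounded factor, and the stronger one makes the function $1$-Lipschitz.

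\begin{lemma}\label{lem:stretch}
Let $u$ solve \eqref{eq:pde}, let $X=W^{-1}\nabla u$, and for $0<\lambda\le1$ define a metric $g'$ by $(g')^{-1}=g^{-1}-\lambda^2X\otimes X$. Then
\begin{equation}\label{eq:stretch}
S(g',\mu)\ge S(g,\mu)+\lambda^2\Big(\frac{|\nabla^2u|^2}{2W^6}-2\tau|\nabla f|\Big),
\end{equation}
where the right side is computed with $g$. For $\lambda=1$ we have $g'=g+du^2$. For $\lambda=\frac12$ we have $g'=g+(4+3|\nabla u|^2)^{-1}du^2\le\frac43g$.
\end{lemma}

\begin{proof}
The inequality is clear in the interior of $\{\nabla u=0\}$, so by continuity we may assume that $w=|\nabla u|>0$. Let $\nu=\nabla u/w$, $s=\lambda w/W$, and $\theta=\sqrt{1-s^2}$. For a vector field $Y$ put $\Pi(Y)=(\Div_\mu Y)^2+2Y(\Div_\mu Y)$. The level sets $\Sigma$ of $u$ move with speed $1/w$, so \eqref{eq:slice} reads
\[
S(g_\Sigma,w^{-1}\mu_\Sigma)=S(g,\mu)+|A|^2+\Pi(\nu)+|\nabla_\Sigma\log w|^2 .
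\]
Passing to $g'$ leaves $g_\Sigma$ unchanged and multiplies each of $\nu$, $A$, $w$, and $\rho$ by $\theta$. The left side is thus the same for both metrics, and
\[
S(g',\mu)-S(g,\mu)=s^2|A|^2+\Pi(\nu)-\Pi(\theta\nu)+|\nabla_\Sigma\log w|^2-|\nabla_\Sigma\log(\theta w)|^2 .
\]

Let primes on functions denote derivatives along $\nu$. For any function $a$,
\[
\Pi(a\nu)=a^2\Pi(\nu)+4aa'\Div_\mu\nu+(a')^2+2aa''.
\]
Since $s^2+\theta^2=1$, we get $\Pi(\nu)-\Pi(\theta\nu)=\Pi(s\nu)+(s')^2+(\theta')^2$. Here $s'=\lambda w'/W^3$, and by \eqref{eq:pde},
\[
\Pi(s\nu)=\lambda^2\Pi(X)\ge2\lambda^2\tau X(u-f)\ge-2\lambda^2\tau|\nabla f|.
\]
Next, $\nabla_\Sigma\log\theta=-\kappa\nabla_\Sigma\log w$, where $\kappa=s^2/(\theta W)^2$ lies between $\lambda^2w^2/W^4$ and $1$. The tangential terms therefore contribute $\kappa(2-\kappa)|\nabla_\Sigma\log w|^2\ge\lambda^2W^{-4}|\nabla_\Sigma w|^2$. The result follows because $|\nabla^2u|^2=w^2|A|^2+2|\nabla_\Sigma w|^2+(w')^2$.
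\end{proof}

The next proposition is the main application of the degree inequality. It says that any excess $Q$ in the weighted scalar curvature is bounded in $L^1$ on the region that carries the fundamental class.

\textbf{Notation:} on a closed weighted manifold, $\av(a)$ is the average of $a$ with respect to $\mu$.

\begin{proposition}\label{prop:thick}
Let $(M^n,g,\mu)$ be closed and oriented, with $\mu\le dV\le C_0\mu$. Suppose that $S(g,\mu)\ge Q-K$, where $Q\ge0$ is smooth and $K\ge1$ is constant. For every $\eps>0$ there is a smooth function $\phi:M\to[0,1]$ such that
\begin{equation}\label{eq:thick1}
\av\big(|\nabla\phi|^2+Q\phi^2\big)\le C(n,C_0,\eps)K,\qquad\av\big(\phi(1-\phi)\big)\le\eps,
\end{equation}
and such that for all smooth $1$-Lipschitz functions $f_0,\dots,f_n$ with $|f_0|\le1$,
\begin{equation}\label{eq:thick2}
\Big|\int_M(1-\phi)f_0\,Jf\Big|\le\eps\,\mu(M).
\end{equation}
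\end{proposition}

\begin{proof}
Let $\eta\in(0,1)$ be small, and let $C$ denote constants depending only on $n$ and $C_0$. For $\Lambda>0$ solve
\[
-2\Delta_\mu\phi+Q\phi=\Lambda(1-\phi).
\]
Then $0\le\phi\le1$, and $\av(2|\nabla\phi|^2+Q\phi^2)=\Lambda\av(\phi(1-\phi))$. Expand the constant function $1$ in eigenfunctions of $-2\Delta_\mu+Q$, with eigenvalues $\lambda_i\geq0$. This gives $\av(\phi(1-\phi))=\sum c_i^2\Lambda\lambda_i(\Lambda+\lambda_i)^{-2}$ with $\sum c_i^2=1$. Hence
\[
\int_0^\infty\av\big(\phi(1-\phi)\big)\frac{d\Lambda}\Lambda\le1 ,
\]
and there is a value $\Lambda$ between $K\eta^{-4}$ and $K\eta^{-4}\exp(\eta^{-8})$ for which $\av(\phi(1-\phi))\le\eta^8$. Fix this value. Then \eqref{eq:thick1} holds, provided that $\eta\le\eps$ depends only on $n$, $C_0$, and $\eps$.

Let $\psi=1-\phi$ and $\mu_1=(1+\phi)\mu$. By \eqref{eq:weight},
\[
S(g,\mu_1)\ge Q-K+\frac{\Lambda\psi-Q\phi}{1+\phi}+\frac14|\nabla\psi|^2\ge\frac\Lambda2\psi+\frac14|\nabla\psi|^2-K.
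\]
Put $c^2=\Lambda\eta^4\ge K$, and replace $g$, $\mu$, $f$ by $c^2g$, $c^n\mu$, $cf$. This does not affect \eqref{eq:thick2}, and $f_0,\dots,f_n$ remain $1$-Lipschitz. After this rescaling,
\[
S(g,\mu_1)\ge\tfrac12\eta^{-4}\psi+\tfrac14|\nabla\psi|^2-1,\qquad\av|\nabla\psi|^2\le\eta^4 .
\]

We cannot apply Corollary~\ref{cor:current} to $\psi$, since it has no Lipschitz bound. So let $v$ solve $\Div_{\mu_1}(W^{-1}\nabla v)=v-\psi$, and let $g'=g+dv^2$. Then $0\le v\le1$, the function $v$ is $1$-Lipschitz for $g'$, and $dV_{g'}=W\,dV$. Comparing $v$ with $\psi$ in the functional of Lemma~\ref{lem:pde} gives
\[
\av\big(W-1+(v-\psi)^2\big)\le C\eta^4 .
\]
By Lemma~\ref{lem:stretch} with $\lambda=\tau=1$, we have $S(g',\mu_1)\ge\frac12\eta^{-4}\psi-5$. Thus $\psi\le C\eta^2$ on the set $E$ where $S(g',\mu_1)<(2n+4)\eta^{-2}$, and
\[
\int_Ev\,dV_{g'}\le\int_M\big(W-1+|v-\psi|+C\eta^2\big)dV\le C\eta^2\mu(M).
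\]
Also $|M|_{g'}\le C\mu(M)$. Apply Corollary~\ref{cor:current} on $(M,g',\mu_1)$ to $v$ and to $v(1+f_0)/4$. This gives $|\int vf_0\,Jf|\le C\eta\,\mu(M)$. Replacing $v$ by $\psi$ changes the integral by at most $C\eta^2\mu(M)$, so \eqref{eq:thick2} holds for small $\eta$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec5}

We prove a more precise statement, which will be needed again in Section~\ref{sec7}. The regularization $u$ takes place at the length scale $\tau^{-1/2}$. The parameter $\delta$ records that $u-f$ is much smaller than this scale, and it is important that the constant $C$ below does not depend on $\delta$. Throughout this section $\mu=dV_g$.

\begin{proposition}\label{prop:main}
Given $n$ and $0<\eps<1$, there are constants $C=C(n,\eps)$ and $\delta_0=\delta_0(n,\eps)>0$ such that the following holds for all $0<\delta\le\delta_0$. Let $(M,g)$ and $f$ be as in Theorem~\ref{t:main}, with $f$ smooth. Then there is a number $\tau\in[1,C(n,\delta)]$, a smooth map $u:M\to\rr^n$ with $\sup|u_i|\le\sup|f_i|$, and a smooth function $\zeta:M\to[0,1]$, such that
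\begin{enumerate}
\item[(i)] $\av|u-f|^2\le n\delta/\tau$;
\item[(ii)] $C^{-1}g\le u^*g_{\mathbb E}\le Cg$ on $\supp\zeta$;
\item[(iii)] $\av\big(|\nabla\zeta|^2+\zeta^2|\nabla^2u|^2+\zeta^2|R_g|\big)\le C\tau$;
\item[(iv)] $\av(\zeta(1-\zeta))\le C(n)\eps$, and $|\int_M(1-\zeta)f_0\,Jf|\le C(n)\eps|M|$ for every smooth $1$-Lipschitz function $f_0:M\to[-1,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the coordinates.} Consider any metric $\bar g\ge g$ and one component $f_i$. Let $u_\tau$ solve \eqref{eq:pde} on $(M,\bar g,\mu)$ with datum $f_i$, and let $E(\tau)=\av(W+\frac\tau2(u_\tau-f_i)^2)$. Since $u_\tau$ is a minimizer,
\[
1\le E(\tau)\le\sqrt2,\qquad E(\tau)-E(\tau/2)\ge\frac\tau4\av(u_\tau-f_i)^2 .
\]
So given $\tau',\delta'>0$ and an integer $m\ge2/\delta'$, one of the values $\tau=2\tau',\dots,2^m\tau'$ satisfies $\tau\av(u_\tau-f_i)^2\le\delta'$.

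Define $\delta_n=\delta$, $m_i=\lceil2/\delta_i\rceil$, and $\delta_{i-1}=2^{-m_i}\delta_i$ for $i\geq2$. Starting from $g^{(0)}=g$ and $\tau_0=1$, apply the preceding paragraph to $\bar g=g^{(i-1)}$, for $i=1,\dots,n$ in turn. We obtain $\tau_i\in[\tau_{i-1},2^{m_i}\tau_{i-1}]$ and a solution $u_i$ with $\tau_i\av(u_i-f_i)^2\le\delta_i$. Let $g^{(i)}$ be the metric obtained by stretching $g^{(i-1)}$ along $u_i$ with $\lambda=\frac12$. Set $\tau=\tau_n$. Then (i) holds and $\tau\le C(n,\delta)$. Also $g\le g^{(i)}\le(4/3)^ng$, and so $\av|du|\le C(n)$.

\emph{Step 2: the Hessian estimate.} By Lemma~\ref{lem:stretch},
\[
S(g^{(n)},\mu)\ge Q-(n+1)\tau,\qquad Q=R_g+1+\sum_{i=1}^n\frac{|\nabla^2u_i|^2}{8W_i^6},
\]
where the $i$-th term is computed with $g^{(i-1)}$. Let $\phi$ be the function given by Proposition~\ref{prop:thick} for $(M,g^{(n)},\mu)$. Then $\av(|\nabla\phi|^2+Q\phi^2)\le C\tau$.

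Let $\mathsf G$ be the Gram matrix $(\langle du_i,du_j\rangle_g)$, and consider the set where $\tr\mathsf G\le2\eps^{-2}$. There each $W_i\le C$. By the formula for $g^{(i)}$ in Lemma~\ref{lem:stretch}, the connections of $g^{(i)}$ and $g^{(i-1)}$ differ by at most $C\sqrt Q$ on this set. Hence the Hessian with respect to $g$ satisfies $|\nabla^2u|^2\le CQ$ there. It follows that if $b$ is a smooth function of a symmetric matrix that vanishes when the trace exceeds $2\eps^{-2}$, then
\begin{equation}\label{eq:gram}
\av\big|\nabla\big(\phi\,b(\mathsf G)\big)\big|^2\le C(n,\eps,b)\,\tau .
\end{equation}

\emph{Step 3: the cutoff.} Fix a smooth $\chi:\rr\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Among the numbers $\sigma=2^{-j}\eps^{2n}$, $1\le j\le\lceil1/\eps\rceil$, choose one for which $\{\sigma<\det\mathsf G<2\sigma\}$ has volume at most $\eps|M|$. Set
\[
b_1=1-\chi(\eps^2\tr\mathsf G),\qquad b_2=b_1\,\chi(\sigma^{-1}\det\mathsf G),\qquad\zeta=\phi\,b_2 .
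\]
Then (ii) is clear, and (iii) follows from Step 2. Since $\av|du|\le C(n)$, the set $\{b_1\ne1\}$ has volume at most $C(n)\eps|M|$. The first part of (iv) now follows from $\zeta(1-\zeta)\le\phi(1-\phi)+b_2(1-b_2)$.

\emph{Step 4: the set where $du$ degenerates.} Write
\[
1-\zeta=(1-\phi)+\phi(1-b_1)+\phi(b_1-b_2).
\]
By \eqref{eq:thick2} and Step 3, the first two terms contribute at most $C(n)\eps|M|$ to the integral in (iv). On the support of $b_1-b_2$ we have $\tr\mathsf G\le2\eps^{-2}$ and $\det\mathsf G\le\eps^{2n}$, so the least eigenvalue of $\mathsf G$ is at most $\eps^2$. Using a partition of unity on this compact set of nonnegative matrices, write $b_1-b_2=\sum_a b_a(\mathsf G)$. The sum runs over finitely many unit vectors $a\in\rr^n$, each $b_a\ge0$, and $|d(a\cdot u)|\le2\eps$ wherever $b_a(\mathsf G)\neq0$. These choices depend only on $n$, $\eps$, and $\sigma$.

We have $Jf=d(a\cdot f)\wedge\omega_a$, where $\omega_a=f^*(\iota_a\,dy_1\wedge\cdots\wedge dy_n)$ is closed and $|\omega_a|\le C(n)$. By Stokes' theorem,
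\[
\int_M\phi b_af_0\,Jf=\int_M\phi b_af_0\,d(a\cdot u)\wedge\omega_a+\int_Ma\cdot(u-f)\,d(\phi b_af_0)\wedge\omega_a .
\]
Summed over $a$, the first terms on the right are at most $C(n)\eps|M|$ in absolute value. By (i) and \eqref{eq:gram}, the second terms are at most $C\sqrt{\delta/\tau}\,\sqrt\tau\,|M|=C\sqrt\delta\,|M|$. Choosing $\delta_0$ so that $C\sqrt{\delta_0}\le\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A $1$-Lipschitz function on $M$ is a limit in $C^0\cap W^{1,n}$ of smooth $1$-Lipschitz functions, so we may assume that $f$ and $f_0$ are smooth. Apply Proposition~\ref{prop:main} with $\delta=\min(\delta_0,\eps/n)$, so that $\tau\le C(n,\eps)$. By (iii) and the coarea formula, $\zeta$ has a regular value $s\in(\frac23,\frac34)$ whose level set has area at most $C|M|$. Let $G=\{\zeta>s\}$. Since $(g_{ij})=\mathsf G^{-1}$, conclusions (1) and (2) follow from (ii) and (iii). Since $|1_G-\zeta|\le4\zeta(1-\zeta)$, property (iv) gives (3) with $C(n)\eps$ in place of $\eps$. This suffices, because $\eps$ is arbitrary.
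\end{proof}

\section{Proof of Theorem \ref{t:flat}}
\label{sec6}

We first prove a quantitative statement about a single manifold.

\begin{proposition}\label{prop:patch}
Given $n$ and $0<\eps<1$, there is $r=r(n,\eps)>0$ such that for $(M,g)$, $f$, and $f_0$ as in Theorem~\ref{t:main},
\[
\Big|\int_Mf_0\,Jf\Big|\le\int_{\mathcal R_{\eps,r}(M)}|f_0|\,dV+2\eps|M| .
\]
\end{proposition}

\begin{proof}
Let $G$ and $u$ be given by Theorem~\ref{t:main}. Since $|Jf|\le1$, it suffices to show that $|G\setminus\mathcal R_{\eps,r}|\le\eps|M|$. Cut $G$ along the preimage under $(g_{ij})$ of a cubical grid in the space of symmetric matrices, with small mesh depending on $n$ and $\eps$. By (2) and the coarea formula, the grid can be translated so that the resulting open pieces $G_a$ satisfy $\sum|\partial G_a|\le C|M|$. By (1), we can compose $u$ with a linear map to obtain a map $u_a$ that satisfies the first condition of \eqref{eq:patch} on $G_a$.

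For $y\in\rr^n$ let $U_{a,y}=G_a\cap u_a^{-1}(B_r(y))$. Call the pair $(a,y)$ \emph{bad} if
\[
|\partial G_a\cap u_a^{-1}(B_r(y))|>\eps r^{-1}|U_{a,y}|.
\]
Otherwise $U_{a,y}$ is either empty or an $\eps$-Euclidean patch. If $x\in G_a\setminus\mathcal R_{\eps,r}$, then $(a,y)$ is bad for every $y\in B_r(u_a(x))$. By Fubini's theorem,
\[
|B_r|\,|G\setminus\mathcal R_{\eps,r}|\le\sum_a\int_{\{y:\,(a,y)\text{ bad}\}}|U_{a,y}|\,dy\le\frac r\eps\,|B_r|\sum_a|\partial G_a| .
\]
The claim follows by taking $r=\eps^2/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
By \cite[Proposition 2.7]{AK} and inner regularity, $\|T\|(O)$ is the supremum of the finite sums $\sum_a|T(f_0^a,f_1^a,\dots,f_n^a)|$. Here $f_1^a,\dots,f_n^a$ are $1$-Lipschitz, and the $f_0^a$ are Lipschitz, vanish outside $O$, and satisfy $\sum_a|f_0^a|\le1$. Fix such a sum with $N$ terms, and let $L\ge1$ bound the Lipschitz constants of the $f_0^a$. For small $\eps'<\eps$, apply Proposition~\ref{prop:patch} with $\eps'$ to $f_0^a/L$ and $f^a$ on $M_l$. Flat convergence implies weak convergence, so with $r=r(n,\eps')$ we obtain
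\[
\sum_a|T(f_0^a,\dots,f_n^a)|\le\liminf_{l\to\infty}|\mathcal R_{\eps,r}(M_l)\cap O|+2NLV\eps' .
\]
The set $\mathcal R_{\eps,r}$ grows as $r$ decreases. Letting $\eps'\to0$ and taking the supremum gives \eqref{eq:flat}. The remaining assertions follow by taking $O=Y$.
\end{proof}

\section{Proof of Theorem \ref{t:compact}}
\label{sec7}

For the first part, the point is that injectivity passes from $f$ to $u$ outside a small set, because $u-f$ is much smaller than the scale on which $\zeta$ varies.

\begin{proof}[Proof of Theorem~\ref{t:compact}(a)]
Write $g=g_l$. Up to a set of arbitrarily small $g_0$-volume, $M$ is covered by finitely many disjoint closed coordinate balls. We can treat these separately and translate the images apart. So let $\chi:M\to[0,1]$ be a smooth function equal to one on such a ball and supported in a slightly larger one. Let $f:M\to\rr^n$ be a smooth map that restricts to an oriented chart near $\supp\chi$, scaled to be $1$-Lipschitz for $g_0$, and hence for $g$.

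Apply Proposition~\ref{prop:main}. By (iv), with $f_0$ a multiple of $\chi$, the set $\{\chi=1,\ \zeta\le\frac34\}$ has $g_0$-volume at most $C(g_0,V,f,\chi)\eps$. We fix $\eps$ to make this as small as required. Below, $C$ may depend on $g_0,V,f,\chi,\eps$, but not on $\delta$ or $l$.

Since $u$ is an immersion near $\supp\zeta$, the function
\[
m(y)=\sum_{x\in u^{-1}(y)}\zeta(x)\chi(x)
\]
is smooth and compactly supported, and $\int|\nabla m|\,dy\le C\sqrt\tau$. Write $\zeta=\zeta^++\zeta^-$, where $\pm Ju>0$ on the support of $\zeta^\pm$. Let $\ell=\delta^{1/4}\tau^{-1/2}$, and let $\beta:\rr^n\to[0,1]$ satisfy $|\nabla\beta|\le C/\ell$. Replace $du_i$ by $df_i$ one factor at a time, integrating by parts, and then replace $\beta(u)$ by $\beta(f)$. By (i)--(iii) we find
\[
\Big|\int_M\zeta^\pm\chi\,\big(\beta(u)Ju-\beta(f)Jf\big)\Big|\le C\int_M|u-f|\big(|\nabla\zeta|+\ell^{-1}\big)dV\le C\delta^{1/4}.
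\]
Since $f$ is injective and $Jf>0$ on $\supp\chi$, it follows that
\[
\int\beta m\,dy=\int_M(\zeta^+-\zeta^-)\chi\,\beta(u)Ju\le\int\beta\,dy+C\delta^{1/4}.
\]
Take $\beta$ to be the mollification at scale $\ell$ of the indicator function of $\{m>1\}$. Mollification changes $m$ by at most $C\ell\sqrt\tau$ in $L^1$, and so
\begin{equation}\label{eq:onesheet}
\int(m-1)_+\,dy\le C\delta^{1/4}.
\end{equation}

For regular values $s\in(\frac23,\frac34)$ of $\zeta\chi$ and $s'\in(\frac76,\frac43)$ of $m$, let
\[
G=\{\zeta\chi>s\}\cap\{m\circ u<s'\}.
\]
Two points of $\overline G$ with the same image would give $m>\frac43$ there, so $u$ embeds $\overline G$. By \eqref{eq:onesheet}, the second condition removes volume at most $C\int_{\{m\ge7/6\}}m\,dy\le C\delta^{1/4}$. We fix $\delta$ to make this as small as required, and then $\tau$ is bounded independently of $l$. By the coarea formula, $s$ and $s'$ can be chosen so that $|\partial G|$ is also bounded. Conclusions (1) and (2) hold as before.

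Finally, the indicator functions of $u_l(G_l)$ and the metric coefficients extended by zero are bounded in $BV\cap L^\infty$, with support in a fixed ball. They therefore subconverge in every $L^p$, $p<\infty$, and the ellipticity bounds pass to the limit.
\end{proof}

For the second part we use the compactness theorem for convex integral functionals \cite[Chapters 20 and 21]{DalMaso}. Fix $1<p<\infty$. Every subsequence of the $p$-energies of $g_l$ has a further subsequence that $\Gamma$-converges to a functional given in coordinates by $\int\Phi_p(x,dv)\,dx$, with $\Phi_p(x,\cdot)$ convex and of $p$-growth. The minima of Dirichlet problems converge as well. By Lebesgue differentiation, for almost every $x$ and every covector $a$,
\begin{equation}\label{eq:cell}
\Phi_p(x,a)=\lim_{r\to0}\lim_{l\to\infty}\frac1{|B_r|}\min\Big\{\int_{B_r(x)}|dv|_{g_l}^p\,dV_{g_l}:\ v(y)=a\cdot y\text{ on }\partial B_r(x)\Big\},
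\end{equation}
where $B_r(x)$ is a coordinate ball. Our task is to identify $\Phi_p$.

\begin{proof}[Proof of Theorem~\ref{t:compact}(b)]
Fix a subsequence along which the $2$-energies $\Gamma$-converge and $dV_{g_l}$ converges weakly, to $\vartheta\,dx$ in oriented coordinates. Given $p$, consider any further subsequence along which the $p$-energies $\Gamma$-converge. We claim that for almost every $x$ there is an invertible matrix $A$ with
\begin{equation}\label{eq:identify}
\vartheta(x)=\det A,\qquad\Phi_q(x,a)=|aA^{-1}|^q\det A\quad\text{for }q=2\text{ and }q=p.
\end{equation}
The matrix $g_\infty=A^{T}A$ is then determined by $\Phi_2/\vartheta$. So it defines a measurable, bounded, uniformly positive metric that does not depend on $p$ or on the further subsequence. The $\Gamma$-convergence for every $p$ follows. The eigenvalues converge by the min-max principle and Rellich's theorem. The distances $d_p(x,y)=\sup\{|v(x)-v(y)|:\int|dv|^pdV\le1\}$ converge because $W^{1,p}$ embeds compactly in $C^0$ for $p>n$.

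To prove the claim, take $G_l$ and $u_l$ from part (a), and regard all functions as functions on $M$. The products of $1_{G_l}$ with $1$, with $u_l$, with the coefficients $(g_l)_{ij}$ in the coordinates $u_l$, and with the sign of $Ju_l$ are bounded in $BV$. Pass to a subsequence along which they converge in $L^1$, and along which the area measures of $\partial G_l$ converge weakly to a measure $\pi$. The limit $G$ of the sets $G_l$ satisfies $|M\setminus G|_{g_0}\le\eps$. Since $\eps$ is arbitrary, it suffices to treat almost every $x\in G$. We may therefore assume that $x$ is a Lebesgue point of $\vartheta$ and of all these limits, that \eqref{eq:cell} holds at $x$ for both exponents, and that $\pi(B_r(x))=O(r^n)$. We may also assume that the limit of $1_{G_l}u_l$ is differentiable at $x$ in the $L^1$ sense \cite[Theorem 3.83]{AFP}.

Let $r_k\to0$, let $l_k\to\infty$ sufficiently fast, and rescale $B_{r_k}(x)$ to the unit ball $B$. Denote the rescaled metrics by $\gamma_k$. Rescale $u_{l_k}$ in the same way, and compose it with a translation and a fixed linear map. We obtain maps $U_k$ that converge in $L^1_{\mathrm{loc}}$ to a linear map $A$, and satisfy
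\begin{equation}\label{eq:blowup}
\gamma_k-U_k^*g_{\mathbb E}\to0\quad\text{and}\quad\sqrt{\det\gamma_k}-\det dU_k\to0\qquad\text{in measure.}
\end{equation}
Truncate the components of $U_k$ at a large fixed height. The absolutely continuous parts of their derivatives are uniformly bounded. The singular parts tend to zero, since the rescaled boundaries have area $O(r_k)$. By Lipschitz approximation \cite[Theorem 5.34]{AFP}, we can alter the $U_k$ on sets of measure tending to zero so that they become uniformly Lipschitz on $B$. Then \eqref{eq:blowup} still holds, and $U_k\to A$ uniformly. The weak continuity of determinants gives $\vartheta(x)=\det A$. In particular $A$ is invertible.

The $q$-energy of the function $aA^{-1}U_k$ with respect to $\gamma_k$ tends to $|B|\,|aA^{-1}|^q\det A$. These functions are uniformly Lipschitz and converge uniformly to $a\cdot y$, so their boundary values can be corrected at a cost that tends to zero. By \eqref{eq:cell}, this gives the upper bound for $\Phi_q$ in \eqref{eq:identify}.

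For the lower bound, assume $a\neq0$, let $e$ be the unit vector in the direction of $aA^{-1}$, and let $\omega_k=U_k^*(\iota_e\,dy_1\wedge\cdots\wedge dy_n)$. This form is closed and uniformly bounded, and $|\omega_k|_{\gamma_k}\to1$ in measure. For any competitor $v$,
\[
\int_Bdv\wedge\omega_k=\int_Bd(a\cdot y)\wedge\omega_k\longrightarrow|B|\,|aA^{-1}|\det A .
\]
By H\"older's inequality, the left side is at most $\|dv\|_{L^q(\gamma_k)}\big(|B|\det A+o(1)\big)^{1-1/q}$. This gives the lower bound and proves \eqref{eq:identify}.
\end{proof}

\end{document}
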